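# Linear overhead and the necessity of restarts in CDCL simulations

Claude

*Autonomous unpublished manuscript*

**Abstract.** Beame and Sun proved that CDCL(⊕), given nondeterministic decisions and restarts, can follow a Res(⊕) refutation with $n$ variables and $M$ steps while learning $2n^2M$ clauses. The resulting proof has $O(n^3M)$ steps, and the same bounds hold for classical CDCL and Resolution. We lower the number of learned clauses to $nM$ for every asserting scheme. For 1-UIP learning, with a suitable propagation order and restarts allowed immediately after learning, we lower the proof length to $n(M+1)$. In the classical case this overhead is optimal up to a logarithmic factor.

We then show that restarts cannot be removed from the classical simulation. We construct CNF formulas with polynomial-size regular Resolution refutations on which every CDCL run with at most $n^{0.9}$ restarts learns $n^{\Omega(\log n)}$ clauses. This holds for all choices of decisions, propagation order, and asserting clauses. In particular, CDCL without restarts does not polynomially simulate Resolution.

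## 1 Introduction

A conflict-driven clause learning (CDCL) solver that reports unsatisfiability has in effect written a Resolution refutation [2]. The main theoretical evidence for the strength of CDCL is the converse: with the right decisions and restarts, it matches any Resolution refutation up to a polynomial factor [1, 15].

Beame and Sun [4] extended this correspondence to parity reasoning. Their algorithm CDCL(⊕) branches on parity equations and learns disjunctions of them, and they proved that it simulates the proof system Res(⊕) of Itsykson and Sokolov [12]. Given a refutation with $n$ variables and $M$ steps, the solver learns at most $2n^2M$ clauses and produces a proof of length $O(n^3M)$. Their argument also applies to classical CDCL, where it matches the best previous bound [7].

We study two questions left by this theorem: how large the overhead has to be, and whether the restarts are needed. Both were open even for classical CDCL [13, 14, 18].

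### 1.1 Our contributions

In Section 3, we improve the simulation in both the parity and the classical setting. Under exactly the hypotheses of [4], $nM$ learned clauses and $M$ restarts suffice. If the solver uses 1-UIP learning, chooses its propagation order, and may restart immediately after learning, then its whole proof has at most $n(M+1)$ steps. For classical CDCL, this is within a logarithmic factor of the lower bound in [18].

In Section 4, we prove that classical CDCL without restarts does not polynomially simulate Resolution, or even regular Resolution. The lower bound is $n^{\Omega(\log n)}$, and it survives $n^{0.9}$ restarts. The solver is the standard one: it propagates to a fixed point before each decision, learns an asserting clause at each conflict, and backjumps. All its other choices are nondeterministic.

This lower bound concerns solvers that decide literals. We do not determine whether restarts remain necessary when arbitrary parity decisions are allowed.

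### 1.2 Related work

Vinyals, Li, Fleming, Kolokolova, and Ganesh [18] raised the question of the optimal overhead and proved a nearly linear lower bound. They also obtained linear overhead for proof systems that contain 1-UIP derivations but are not tied to executions of a solver. We borrow their idea of charging each lemma to the shortening of a remaining derivation. We combine it with absorption [1, 15], in the form introduced in [4].

CDCL without restarts simulates Resolution if the formula is first extended with new variables [3]. Separations between solvers with and without restarts are known for particular heuristics [13], but not for nondeterministic decisions. The question has also been studied through pool resolution [16] and regWRTI [9], where the natural candidates for a separation turned out to be easy [8, 10]. Those systems may ignore conflicts and contain regular Resolution, so our lower bound does not apply to them.

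Our formulas are pebbling contradictions [6] with additional clauses. We use the random restriction method for XOR substitution, described in [5] and credited there to Alekhnovich and Razborov, and Cook's disjoint paths in a pyramid [11]. Adding clauses whose forced propagations harm the solver is in the spirit of Vinyals's pitfall formulas [17], which target particular decision heuristics.

### AI disclosure

This article, including its proofs, was produced by an AI system. The proofs have not been machine-checked.

## 2 Preliminaries

We use the notation of [4]. A parity equation in $n$ variables is a vector in $\mathbb F_2^{n+1}$. We write $\bot$ for $[0=1]$ and $\lnot f$ for $f+\bot$. A *linear clause* $C$ is a disjunction of equations, and $\operatorname{neg}(C)$ is the span of their negations. A consistent set of equations $U$ *falsifies* $C$ if $\operatorname{neg}(C)\subseteq\operatorname{span}(U)$. It *assigns* $f$ if its span contains $f$ or $\lnot f$.

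A clause $C$ *propagates* $\bot$ from $U$ if $U$ falsifies $C$. Otherwise, it propagates $g$ if $C\land U\Rightarrow g$ and $U\not\Rightarrow g$. In that case $C$ is equivalent to $g$ on the solutions of $U$ [4, Section 3.1]. For Boolean clauses and literals, this is ordinary unit propagation. The definition immediately gives the following.

**Fact 2.1.** *Suppose that $C$ propagates $g$ from $U$, and that $U'$ is consistent with $U\subseteq\operatorname{span}(U')$. Then $g\in\operatorname{span}(U')$, or $C$ propagates $g$ or $\bot$ from $U'$.*

Fix a clause database. A consistent subspace is *closed* if no clause propagates from it. By Fact 2.1, propagation that starts inside a closed subspace stays inside it. So there are two cases for a consistent set $U$. Either every maximal sequence of propagations reaches $\bot$, and we call $U$ *conflict-like*, or all such sequences end in the same closed subspace $\operatorname{cl}(U)$. Enlarging $U$ or the database preserves being conflict-like.

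**The proof system.** The lines of a Res(⊕) refutation are consistent subspaces. Each is either $\operatorname{neg}(C)$ for an input clause $C$ or follows by *addition*:

$$\frac{\operatorname{span}(V',\lnot f)\qquad \operatorname{span}(W',\lnot g)}{\operatorname{span}(V',W',\lnot(f+g))}.$$

The last line is the zero subspace. This formulation is polynomially equivalent to the original one [4, Section 4.2]. A Resolution step is the special case in which everything is spanned by literals and $g=\lnot f$.

**The solver.** CDCL(⊕) maintains a trail of equations, in which each decision begins a new *level*. It propagates, in any order, until it reaches a closed subspace or a conflict. It then acts as follows.

- At a closed subspace, it decides an unassigned equation or restarts. A restart removes all levels above level 0.
- At a conflict on level 0, it reports unsatisfiability.
- At any other conflict, it learns an *asserting clause* $D$. This means that the trail falsifies $D$, that $\operatorname{neg}(D)$ is conflict-like using the trail's reason clauses, and that $D$ propagates from the end of some earlier level. The solver backjumps to the end of the least such level, the *asserting level*.

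*Classical CDCL* is the same algorithm with literal decisions and Boolean clauses.

The *1-UIP scheme* starts with the falsified clause and walks backward through the last level. It makes at most one addition per position and stops at the first asserting clause. Once it has processed all positions after $t$, its current clause is falsified by the trail up to position $t$. It stops at the last decision at the latest [4, Section 3.3]. The *length* of a 1-UIP run's proof is the total number of these additions, including at most $n$ for the final conflict.

**Proposition 2.2** (Learned clauses propagate). *Let $D$ be a learned clause, and let $Z$ be the span of the trail before the last decision. Then $D$ propagates an equation other than $\bot$, both from its asserting level and from $Z$.*

*Proof.* Before $D$ is added, every level except the last ends in a closed subspace. This holds when the next decision is made, and it persists because no learned clause propagates below its asserting level.

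Since $\operatorname{neg}(D)$ is conflict-like, it is not contained in $Z$. Thus $D$ propagates some $g\ne\bot$ from its asserting level. The full trail falsifies $D$, so it implies $\lnot g$, and hence $g\notin Z$. By Fact 2.1, $D$ propagates $g$ from $Z$. ∎

## 3 Simulation of Res(⊕) with linear overhead

The simulation makes the lines of a refutation conflict-like, one at a time. Its basic task is described by the following notion.

**Definition 3.1** ([4]). A pair $(V',\lnot f)$ is *absorbed* if $V'$ is conflict-like or $f\in\operatorname{cl}(V')$.

The procedure of [4] absorbs a pair in up to $n$ rounds, and its analysis allows each round a cascade of $n$ conflicts. We save one factor of $n$ because a cascade can occur only in the last round. We save another because each addition made by 1-UIP shortens the propagation needed in the next round.

For the second saving, call a run *guided* if it uses 1-UIP learning, chooses its own propagation order, and may restart immediately after a backjump, before propagating.

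**Lemma 3.2** (Cost of absorption). *Suppose that $\operatorname{span}(V',\lnot f)$ is conflict-like and the solver is at level 0. There are decisions that make it halt, or absorb $(V',\lnot f)$ and return to level 0, using at most one restart and at most $n$ learned clauses. In a guided run, these clauses can be derived with at most $n$ additions in total.*

*Proof.* Fix a basis of $V'$, and let $p=\dim V'$. While the pair is not absorbed, perform the following round.

First decide, one by one, the basis equations that are missing from the span of the trail. Since $V'$ is not conflict-like, the trail stays inside $Z=\operatorname{cl}(V')$. These decisions are therefore legal and cause no conflict, and at the end the trail spans $Z$.

We have $f\notin Z$ because the pair is not absorbed. We have $\lnot f\notin Z$ because $\operatorname{span}(V',\lnot f)$ is conflict-like. Decide $\lnot f$, reach a conflict, learn a clause $D$, and backjump. All remaining decisions belong to $V'$.

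By Proposition 2.2, learning $D$ either makes $V'$ conflict-like or strictly enlarges $\operatorname{cl}(V')$. In every round $p\le\dim Z\le n-1$, so there are at most $n-p$ rounds.

A further conflict after the backjump means that $V'$ has become conflict-like, so it can occur only in the last round. Each further learned clause removes at least one of the at most $p$ remaining decisions. Hence at most $(n-p)+p=n$ clauses are learned. We finish with a restart.

In a guided run, we restart immediately after the backjump of the last round, so each round learns only one clause. In each round, let $\mu\le n$ be the least number of equations that must be propagated from $\operatorname{span}(Z,\lnot f)$ before a clause is falsified. Follow such a shortest sequence $g_1,\dots,g_\mu$. For some $0\le t\le\mu$, the 1-UIP scheme makes at most $\mu-t$ additions and returns a clause $D$ falsified by

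$$\operatorname{span}(Z,\lnot f,g_1,\dots,g_t).$$

Suppose that there is another round, with closure $Z'\supseteq Z$ and minimum $\mu'$. Starting from $\operatorname{span}(Z',\lnot f)$, apply the reasons of $g_1,\dots,g_t$ in order, skipping equations that are already known. By Fact 2.1, we reach a conflict along the way or end by falsifying $D$. Thus $\mu'\le t$, and the round used at most $\mu-\mu'$ additions. The last round uses at most its own $\mu$, so the total telescopes to at most $n$. ∎

**Theorem 3.3** (Improved simulation). *Suppose that a set of linear clauses in $n$ variables has a Res(⊕) refutation with $M$ additions.*

1. *For every asserting scheme and every propagation order, there are decisions with which CDCL(⊕) reports unsatisfiability after at most $M$ restarts and $nM$ learned clauses.*
2. *There is a guided run that meets these bounds and whose proof has length at most $n(M+1)$.*

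*Both statements also hold for Resolution and classical CDCL.*

*Proof.* The input lines are conflict-like. Process the additions in order. Suppose that the premises $\operatorname{span}(V',\lnot f)$ and $\operatorname{span}(W',\lnot g)$ are conflict-like, and absorb $(V',\lnot f)$ using Lemma 3.2.

Suppose that the conclusion were not conflict-like. Its closure would contain $V'$, and hence $f$. It would then contain both $W'$ and $f+\lnot(f+g)=\lnot g$. This is impossible, because the second premise is conflict-like.

After at most $M$ applications of the lemma, the zero subspace is conflict-like, so the solver finds a conflict on level 0. Summing the costs gives both bounds. In the classical case $f$ is a literal and $V'$ has a basis of literals, so all decisions are literals. ∎

Vinyals et al. [18] give formulas with $O(m\log m)$ variables and Resolution refutations of length $O(m\log m)$ on which every asserting scheme needs proofs of length $\Omega(m^2\log m)$. Their bound holds for any propagation order and restart policy. The worst-case overhead of classical 1-UIP proofs therefore lies between $\Omega(n/\log n)$ and $O(n)$.

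## 4 A lower bound for CDCL with few restarts

From now on, all clauses are Boolean and the solver is classical. We identify $\lnot C$ with the partial assignment that falsifies the literals of $C$.

The argument has two parts. Without restarts, the trails of a run form a binary tree, and a random assignment agrees with few of its nodes. The run therefore splits into few *epochs*, each of which is a single conflict or has a wrongly set literal on the trail throughout. We then design the formula so that any one such literal stops the solver from making much progress.

### 4.1 The formula

Let $k$ be a large multiple of 20, and put $L=2^{k/5}$ and $H=k^4$. We use a directed acyclic graph with two kinds of vertices.

- There are *lane vertices* $y_{i,u}$ for $0\le i\le L$ and $0\le u\le H$. We say that $y_{i,u}$ lies in *row* $i$ and *lane* $u$.
- For each $1\le i\le L$, there is a *pyramid* $P_i$ with vertices $z_{i,a,b}$ for $0\le b\le a\le H$. Its *apex* is $z_{i,0,0}$, and its *exit* $u$ is $z_{i,H,u}$.

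For $1\le i\le L$, the edges are

$$y_{i,u}\to y_{i-1,u},\qquad y_{i,u}\to z_{i,0,0},\qquad z_{i,H,u}\to y_{i-1,u},$$

$$z_{i,a,b}\to z_{i,a+1,b},\qquad z_{i,a,b}\to z_{i,a+1,b+1}\qquad(a<H).$$

A path from row $i$ can thus stay in its lane, or change to any lane by passing through $P_i$.

Each vertex has its own *block* of $k$ variables, so there are $n=2^{k/5}k^{O(1)}$ variables. A *codeword* is a string $ssss$ with $s\in\{0,1\}^{k/4}$. Distinct codewords have Hamming distance at least 4. A lane vertex is *active* if its block has odd parity, and a pyramid vertex is *active* if its block is a codeword. Since $2n\le2^{k/4}$, we can give every literal $\ell$ its own codeword $c_\ell$.

**Definition 4.1.** The formula $F_k$ has four groups of clauses.

- **Start.** The vertex $y_{L,0}$ is active.
- **Step.** Every active vertex outside row 0 has an active successor.
- **End.** Every vertex in row 0 is inactive.
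- **Trap.** For every literal $\ell$, every pyramid block $z$ that does not contain the variable of $\ell$, and every set $I$ of $k-2$ positions, there is a clause
$$\lnot\ell\ \lor\ \bigvee_{t\in I}\,[\,z[t]\ne c_\ell[t]\,].$$

In the first three groups, the constraint at a vertex involves at most three blocks. We encode it with one clause for each violating assignment to those blocks.

The traps say that if $\ell$ is true, then these pyramid blocks are at distance at least 3 from $c_\ell$. A Resolution proof can ignore the traps, but a solver has to propagate them.

**Proposition 4.2** (Short refutations). *The formula $F_k$ has $n^{O(1)}$ clauses and a regular Resolution refutation of size $n^{O(1)}$.*

*Proof.* There are $2^{O(k)}=n^{O(1)}$ clauses. Order the vertices so that each comes after its successors. In this order, for each vertex $v$ and each active value $\alpha$ of its block, we derive a subclause of the clause $[v\ne\alpha]$. In row 0 these are End clauses.

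For any other $v$, consider the decision tree that reads its successors' blocks, the later one first, and stops as soon as one is active. Under $v=\alpha$, each leaf falsifies a Step clause or a clause derived earlier. The tree gives the required derivation in at most $2^{2k}$ steps.

Finally, resolve the clauses for $y_{L,0}$ with the Start clauses. Along every path of this proof, variables are resolved in one fixed order, so the proof is regular. ∎

### 4.2 Dividing a run into epochs

Fix a run that refutes $F_k$ with $r\le n^{0.9}$ restarts. Suppose, for contradiction, that it learns $S\le2^{k^2/200}$ clauses. We count the empty clause as learned at the final conflict.

The *search forest* has one tree for each of the $r+1$ restart-free parts of the run. Its root represents the empty trail, and any level-0 literals kept from earlier parts form an initial path. Whenever a literal is appended to the trail, we create a new node as a child of the current last node. The forest has at most $(n+1)(S+r+1)$ nodes.

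**Proposition 4.3** (The search forest is binary). *Every node is the target of at most one backjump and has at most two children.*

*Proof.* A backjump goes to a node that is followed on the trail by a decision. By Proposition 2.2, the next literal appended is a propagated one. It stays until the node itself is removed or the solver restarts, so there is no second backjump to that node. A node acquires a child only just after it is created or just after a backjump to it. ∎

We now choose a random partial assignment $\rho$. In each lane block, choose one variable uniformly and leave it *free*. Give all other variables, including all pyramid variables, independent uniform values. The free variables let us activate or deactivate any lane vertex without contradicting $\rho$. Independently, choose one uniformly random *pinned* position in each pyramid block.

A node is *compatible* if $\rho$ falsifies no literal on the path from the root to it. Let $X_h$ consist of all lane variables and all variables of $P_1,\dots,P_h$. Put $w=k^2/100$.

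**Lemma 4.4** (A good restriction). *The assignment $\rho$ and the pinned positions can be chosen so that the following hold, where $C$ ranges over all input and learned clauses.*

1. *At most $2^{0.195k}$ nodes are compatible.*
2. *Under $\rho$, every pyramid block is at distance at least 4 from every codeword.*
3. *For $0\le h\le L$, if $C$ has at least $w$ literals on $X_h$, then $\rho$ satisfies one of them.*
4. *For every literal $\ell$ and every $j$, if $\lnot C$ contradicts $c_\ell$ in at least $k^3$ blocks of $P_j$, then it does so at a pinned position of $P_j$.*

*Proof.* We show that each item fails with probability $o(1)$. Put $q=(1+1/k)/2$.

Given $d$ literals on distinct variables, the probability that $\rho$ falsifies none of them is at most $q^d$. Indeed, the blocks are independent. A lane block containing $m$ of the literals contributes $2^{-m}(1+m/k)\le q^m$, and a pyramid block contributes $2^{-m}$. The same bound holds for satisfying none of them. Note that $q^w\le2^{-k^2/100}e^{k/100}$.

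For (1), there are at most $(r+1)2^d$ nodes at depth $d$, and at most $2^{k^2/200+O(k)}$ nodes in all. The expected number of compatible nodes is therefore at most

$$(r+1)\sum_{d<w}(1+1/k)^d+2^{k^2/200+O(k)}q^w\ \le\ (r+1)\,w\,e^{k/100}+o(1)\ \le\ 2^{0.1945k}k^{O(1)}.$$

Markov's inequality finishes this item.

Item (2) fails with probability at most $n\cdot2^{k/4}(k+1)^3\,2^{-k}$.

In each of (3) and (4), there are at most $2^{k^2/200+O(k)}$ cases to consider. A case of (3) fails with probability at most $q^w$. A case of (4) fails with probability at most $(1-1/k)^{k^3}\le e^{-k^2}$. Union bounds complete the proof. ∎

Fix such a choice. The *base* of a nonempty learned clause is the node to which the solver backjumps after learning it.

**Definition 4.5.** We partition the learned clauses into *epochs*, each with a *witness* literal that is falsified by $\rho$.

- If the base of a clause is incompatible, attach the clause to the first incompatible node on the path from the root to the base. The clauses attached to one node form an epoch, whose witness is the literal of that node.
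- Every other learned clause, including the empty clause, forms an epoch by itself. Its witness is an arbitrary literal falsified by $\rho$.

A pyramid is *clean* if it contains no variable of any witness.

Each epoch consists of consecutively learned clauses. Indeed, if two clauses are attached to a node, then that node stays on the trail between them. Every backjump in between goes to it or to one of its descendants.

By Proposition 4.3, a compatible node is the base of at most one clause and has at most two incompatible children. The number $N$ of epochs is thus at most $3\cdot2^{0.195k}+1$. For large $k$, the number of clean pyramids is at least

$$L-N\ \ge\ Nw. \tag{1}$$

The next proposition shows what the traps accomplish.

**Proposition 4.6** (Learned clauses miss the witness codeword). *Let $D$ belong to an epoch with witness $\ell$. In each block of a clean pyramid, $\lnot D$ assigns at most $k-3$ positions in agreement with $c_\ell$.*

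*Proof.* This is trivial for the empty clause. Otherwise, let $\tau$ be the trail at the base of $D$. By Proposition 2.2, all literals of $\lnot D$ lie in $\tau$ except one, which $\tau$ does not assign.

If the base is compatible, then $\tau$ agrees with $c_\ell$ in at most $k-4$ positions of the block, by Lemma 4.4(2). The claim follows.

Otherwise, $\ell\in\tau$. Since $\tau$ was followed by a decision, no trap is falsified or unit under $\tau$. So $\tau$ agrees with $c_\ell$ in at most $k-3$ positions of the block. If it agrees in fewer, we are done. If it agrees in exactly $k-3$, then it assigns the other three positions too, since an unassigned one would make a trap unit. The remaining literal of $\lnot D$ then lies outside the block. ∎

### 4.3 Progress within an epoch

We measure progress using assignments that activate a path all the way from $y_{L,0}$ to row 0.

**Definition 4.7.** A total assignment $x$ is an *$(h,u)$-state* if the following hold.

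- **(S1)** It agrees with $\rho$ on $X_h$ wherever $\rho$ is defined, and it falsifies every witness.
- **(S2)** It satisfies Start and Step.
- **(S3)** Whenever a pyramid block is within distance 2 of $c_\ell$, the literal $\ell$ is a witness.
- **(S4)** In rows $0,\dots,h$, the active lane vertices are exactly those in lane $u$.

A clause is *$h$-open* if, for some $u$, it is falsified by an $(h,u)$-state and contains no variable of $y_{0,u},\dots,y_{h,u}$.

Informally, an $h$-open clause rules out a path without looking at its last $h+1$ vertices.

**Fact 4.8.** *The empty clause is $L$-open. No input clause is $h$-open for any $h\ge0$.*

*Proof.* Extend $\rho$ so that lane 0 is active and all other lanes are inactive. By Lemma 4.4(2), this is an $(L,0)$-state.

Every $(h,u)$-state satisfies the traps, by (S1) and (S3). The only input clause it falsifies is therefore an End clause on the block of $y_{0,u}$. ∎

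The key proposition says that an epoch advances past at most $w$ clean pyramids. We derive the lower bound from it before giving its proof.

**Proposition 4.9** (One epoch makes little progress). *Suppose that an epoch contains an $h$-open clause, and that at least $w$ of $P_1,\dots,P_h$ are clean. Then for one of the $w$ largest indices $j\le h$ with $P_j$ clean, some input clause or clause of an earlier epoch is $(j-1)$-open.*

**Theorem 4.10** (Restarts are necessary). *For all sufficiently large multiples $k$ of 20, every run of classical CDCL that refutes $F_k$ with at most $n^{0.9}$ restarts learns more than $2^{k^2/200}=n^{\Omega(\log n)}$ clauses. In particular, CDCL without restarts does not polynomially simulate Resolution, or even regular Resolution.*

*Proof.* In the run fixed above, start from the $L$-open empty clause and apply Proposition 4.9 repeatedly. Each application moves to an earlier epoch or to the input, and passes at most $w$ clean pyramids. There are $N$ epochs, so by (1) enough clean pyramids remain at every step. We arrive at an open input clause, contradicting Fact 4.8. The last statement follows from Proposition 4.2. ∎

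To prove Proposition 4.9, we divert the active path into a clean pyramid and label it with the witness codeword. By Proposition 4.6, no clause of the epoch can force a vertex of that path to stay active. This lets us reroute the path, using the following observation.

**Fact 4.11** (Detours; cf. [11]). *Let $\pi$ be a path from the apex of a pyramid to an exit. There are $H$ pairwise disjoint paths, each of which starts at a successor of a vertex of $\pi$ and ends at an exit.*

*Proof.* Write the vertices of $\pi$ as $(a,b_a)$ for $0\le a\le H$. At each $a<H$, take the edge that $\pi$ does not take, and continue in that direction.

If $b_{a+1}=b_a$, this detour consists of the vertices $(a',\,b_a+a'-a)$ for $a'>a$. These detours lie strictly on one side of $\pi$, and they have distinct values of $a-b_a$. If $b_{a+1}=b_a+1$, the detour consists of the vertices $(a',b_a)$ for $a'>a$. These lie strictly on the other side, and they have distinct values of $b_a$. ∎

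*Proof of Proposition 4.9.* Let $\ell$ be the witness of the epoch. Let $D$ be a clause of the epoch that is $h$-open by way of the $(h,u)$-state $x$. By (S1) and Lemma 4.4(3), $D$ has fewer than $w$ variables in $X_h$. So among the $w$ highest clean pyramids with index at most $h$, some $P_j$ contains no variable of $D$.

**A family of assignments.** Let $\mathcal A$ consist of all assignments obtained from $x$ as follows.

1. Deactivate $y_{0,u},\dots,y_{j-1,u}$ by flipping their free variables.
2. Choose a path from the apex of $P_j$ to an exit, and set every block on it to $c_\ell$.
3. Set every other block of $P_j$ to $c_\ell$ with one unpinned position flipped. The position may depend on the block.

All members of $\mathcal A$ coincide outside $P_j$, agree with $\rho$ on $X_0$, and agree with $c_\ell$ at every pinned position of $P_j$. Within $P_j$, exactly the vertices of the chosen path are active. Every member falsifies $D$, because no variable of $D$ has changed.

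**Finding an earlier clause.** Let $D_0$ be the first clause of the epoch that is falsified by some member of $\mathcal A$. Let $T$ be the set of literals that are true in every member that falsifies $D_0$. Then $\lnot D_0\subseteq T$.

Unit propagation from $\lnot D_0$, using clauses that precede $D_0$, reaches a conflict. Let $R$ be the first clause in this propagation that either propagates a literal $\lambda\notin T$ or is the final falsified clause. Put $\beta=\lnot D_0\cup\{\lnot\lambda\}$ in the first case, and $\beta=\lnot D_0$ in the second.

By the definition of $T$, some member $x'\in\mathcal A$ extends $\beta$. All literals assigned before $R$ is used belong to $T$, so

$$\text{every member of }\mathcal A\text{ that extends }\beta\text{ falsifies }R. \tag{2}$$

By the choice of $D_0$, the clause $R$ does not belong to this epoch. It is thus an input clause or belongs to an earlier epoch. We will show that $R$ is $(j-1)$-open.

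**Rerouting the path.** Call a vertex of $P_j$ *blocked* if $\beta$ contradicts $c_\ell$ in its block. Since $x'$ extends $\lnot D_0$, the assignment $\lnot D_0$ does not contradict $c_\ell$ at any pinned position of $P_j$. By Lemma 4.4(4), it blocks fewer than $k^3$ vertices, so $\beta$ blocks at most $k^3$. None of these lies on the path $\pi$ of $x'$.

Since $x'$ falsifies $R$, Lemma 4.4(3) applied to $X_0$ shows that $R$ contains variables from fewer than $w$ lanes.

We have $H>k^3+w$. So one of the disjoint detours of Fact 4.11 contains no blocked vertex and ends at an exit $e$ such that $R$ has no variable in lane $e$. Let $\pi'$ be the path that follows $\pi$ from the apex and then takes this detour.

Modify $x'$ by setting every block on $\pi'$ to $c_\ell$. This is consistent with $\beta$, since no vertex of $\pi'$ is blocked. Each block on $\pi\setminus\pi'$ currently equals $c_\ell$, so Proposition 4.6 shows that $\lnot D_0$ assigns at most $k-3$ of its positions. Thus $\beta$ leaves at least two of them unassigned. Flip one of these that is not pinned.

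The result is a member $x''\in\mathcal A$ that has path $\pi'$ and extends $\beta$. By (2), it falsifies $R$.

**Completing the state.** Obtain $x^*$ from $x''$ by activating $y_{0,e},\dots,y_{j-1,e}$ through their free variables. Since $R$ has no variable in lane $e$, the assignment $x^*$ still falsifies $R$. It remains to check that $x^*$ is a $(j-1,e)$-state.

For (S1), $x^*$ differs from $x$ only on free variables and on $P_j$. Witness variables are assigned by $\rho$ and lie outside the clean pyramid $P_j$, so none of them has changed.

For (S2), rows $j,\dots,L$ and pyramids $P_{j+1},\dots,P_L$ are unchanged. This preserves Start and the Step constraints above row $j$. Every vertex in row $j$ has the active apex of $P_j$ as a successor. Below row $j$, the active vertices are exactly those of $\pi'$ followed by lane $e$, because the lower pyramids are inactive by Lemma 4.4(2).

For (S3), every block of $P_j$ is within distance 1 of $c_\ell$, and hence at distance at least 3 from every other codeword. The literal $\ell$ is a witness, and the other pyramids are unchanged.

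Finally, (S4) holds by construction. Therefore $R$ is $(j-1)$-open. ∎

**Remark 4.12.** The proof uses only two properties of a learned clause: it can be verified by unit propagation from earlier clauses, and it is unit at its base. Theorem 4.10 therefore also holds with clause minimization and with the deletion of learned clauses that are not current reasons. It applies as well to CDCL(⊕) with 1-UIP learning and single-variable decisions, which coincides with classical CDCL on CNF input.

## 5 Conclusion

CDCL(⊕) simulates Res(⊕) with $n$ learned clauses per proof step, and guided runs lengthen the proof by only a linear factor. For classical CDCL, this factor is optimal up to a logarithm. The classical simulation also needs polynomially many restarts: one per proof step suffices, while $n^{0.9}$ in total can leave a superpolynomial gap.

Three questions remain open. We do not know whether linear overhead is necessary for CDCL(⊕). We do not know whether the gap in Theorem 4.10 can be made exponential. Finally, our formula has a trap for every literal, and a formula of polynomial size cannot have one for every parity equation. It is therefore still possible that parity decisions can take the place of restarts.
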